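# The periodic quantum Lorentz gas in the Boltzmann–Grad limit: all times, all couplings, and the failure of the linear Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Griffin and Marklof derived a random flight process for the low-density periodic quantum Lorentz gas. Their derivation needs small coupling and an unproved hypothesis on the perturbation series. With no such hypothesis, we describe every subsequential limit of the dynamics, for all times and couplings. For a nonzero potential, no limit solves the linear Boltzmann equation. In dimension $d$, every limit agrees with the Griffin–Marklof process through order $d+1$ in the coupling. For $d\ge3$ this proves their conjecture that the Boltzmann equation fails at fourth order. If the lattice points near a random sphere converge in law to a Poisson process, their process is the limit for all times and couplings.

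## 1. Introduction

### 1.1 The model

Write $e(z)=\exp(2\pi iz)$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and
$$\hat W(p)=\int W(x)e(-p\cdot x)\,dx,\qquad \tilde a(\eta,y)=\int a(x,y)e(-\eta\cdot x)\,dx .$$
Throughout, $d\ge2$ and $\mathcal L\subset\mathbb R^d$ is any lattice of covolume one. The potential $W$ is real and measurable, with $|W(x)|\le C\langle x\rangle^{-d-\kappa}$ for some $\kappa>0$. For real $\lambda\neq0$ put
$$\mathcal H_r=-\frac{r^2}{8\pi^2}\Delta+\lambda\sum_{\ell\in\mathcal L}W\Big(\frac{x-\ell}r\Big),\qquad \varepsilon=r^d .$$
Let $\operatorname{Op}_r(a)$ be the Weyl quantisation of $r^{d^2/2}a(r^{d-1}x,rk)$. The dynamics in the Boltzmann–Grad scaling of [GM1, GM2] is the unitary group $L_r(t)$ on $L^2(\mathbb R^{2d})$ defined by
$$\operatorname{Op}_r(L_r(t)a)=e(-t\mathcal H_r/\varepsilon)\operatorname{Op}_r(a)\,e(t\mathcal H_r/\varepsilon).$$

Put $E_p=|p|^2/2$, $S_y=\{p:|p|=|y|\}$ and $\nu_y(dp)=\delta(E_p-E_y)\,dp$. Let $T$ be the on-shell $T$-matrix of $\lambda W$. By the optical theorem, the total cross section is
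$$\Sigma(y)=4\pi^2\int|T(y,p)|^2\nu_y(dp)=-4\pi\operatorname{Im}T(y,y).$$

Given $p_1=y$ and $p_2,\dots,p_k\in S_y$, set $w_{jl}=-2\pi i\,T(p_j,p_l)$ and
$$g^{(k)}_{l}(u)=\sum w_{j_0j_1}\cdots w_{j_{n-1}j_n}\prod_{j=1}^k\frac{u_j^{n_j-1}}{(n_j-1)!}.$$
The sum is over paths $1=j_0,\dots,j_n=l$ with distinct consecutive vertices, which visit each $j\le k$ a number $n_j\ge1$ of times. In particular $g^{(1)}_1=1$. The Griffin–Marklof evolution [GM2, §11] is
$$L_{GM}(t)a(x,y)=\sum_{k\ge1}\frac1{(k-1)!}\sum_{l=1}^k\int |g^{(k)}_l(u)|^2\exp\Big(-\sum_j u_j\Sigma(p_j)\Big)\,a\Big(x-\sum_j u_jp_j,\,p_l\Big)\prod_{j=2}^k du_j\,\nu_y(dp_j), \tag{1}$$
where $u_j\ge0$ and $\sum u_j=t$.

The linear Boltzmann semigroup $L_{LB}(t)$ is obtained by keeping only $l=k$ and replacing $|g^{(k)}_k|^2/(k-1)!$ by $|w_{12}\cdots w_{k-1,k}|^2$.

### 1.2 Previous results

The Boltzmann equation holds for random scatterers (Eng and Erdős [EE]) and for a damped model (Griffin [G]). For the undamped crystal, the best results I know are the following.

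* **Unconditional** [GM1]. For $\mathcal L=\mathbb Z^d$ and Schwartz $W$, the coefficients of $1,\lambda,\lambda^2$ in $\langle b,L_r(t)a\rangle$ converge to those of $L_{LB}$. The bound on the remainder diverges as $r\to0$. That paper conjectures that a weak limit exists for all $t$ and $\lambda$, and that the Boltzmann equation fails from order four.
* **Conditional** [GM2]. Let $d\ge3$ and $W$ be Schwartz. Assume that the shifted dual lattice may be replaced by a Poisson process in the whole perturbation series. Then $\langle b,L_r(t)a\rangle\to\langle b,L_{GM}(t)a\rangle$ for $|\lambda|<c_{a,b,W}/\langle t\rangle$.

Gubinelli and Sanjay [GS] record in 2026 that the limit has not been identified. For the related Berry–Tabor problem see [M, V, KMW].

### 1.3 New results

Let $\Lambda=r\mathcal L^*$, a lattice of covolume $\varepsilon$. For a standard Gaussian vector $y$ and $m\in\Lambda$, put
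$$p_m=y+m,\qquad \xi_m=\frac{E_{p_m}-E_y}{\varepsilon},\qquad \Xi_r=\sum_{m\ne0}\delta_{(\xi_m,p_m)}.$$
Point configurations on $\mathbb R\times\mathbb R^d$ carry the vague topology.

**Theorem 1.** *Every sequence $r\to0$ has a subsequence along which $(y,\Xi_r)$ converges in law, say to $(y,\Xi)$. Along any such subsequence, for all $W$, $\lambda$ and $t\ge0$, the operators $L_r(t)$ converge weakly to an operator $L_*(t)$ of the form*
$$\widetilde{L_*(t)a}(\eta,y)=\int P^\eta_t(y,dp)\,\tilde a(\eta,p). \tag{2}$$
*The kernels are given by (12) below, and $P_t^0$ is a probability kernel. Moreover:*

**(a)** *Let $q_t(y)=P^0_t(y,\{y\})$ be the probability that the momenta at times $0$ and $t$ coincide. For a.e. $y$ with $\Sigma(y)>0$,*
$$q_t(y)\ge \exp(-t\Sigma(y)),\qquad 0<\lim_{\tau\to\infty}\frac1\tau\int_0^\tau q_t(y)\,dt<1 .$$

**(b)** *Unless $W=0$ a.e., $L_*$ is not a semigroup. In particular $L_*\ne L_{LB}$.*

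**(c)** *If, given $y$, the process $\Xi$ is Poisson with intensity $d\xi\,\nu_y(dp)$, then $L_*(t)=L_{GM}(t)$ for all $t\ge0$ and all $\lambda$.*

**Theorem 2.** *Let $a,b$ be Schwartz, with $b(x,y)=0$ for $y$ outside a compact subset of $\mathbb R^d\setminus\{0\}$. Let $\varphi\in C_c^\infty(0,\infty)$. The following hold unconditionally as $\lambda\to0$.*

**(i)** $\displaystyle\limsup_{r\to0}\Big|\int\varphi(t)\,\langle b,(L_r(t)-L_{GM}(t))a\rangle\,dt\Big|=o(|\lambda|^{d+1}).$

**(ii)** *For fixed $t>0$ and every $\delta>0$,*
$$\limsup_{r\to0}|\langle b,(L_r(t)-L_{GM}(t))a\rangle|=O(|\lambda|^{d+1-\delta}).$$

**(iii)** *If $d\ge3$, then*
$$\limsup_{r\to0}\Big|\int\varphi(t)\,\langle b,(L_r(t)-L_{LB}(t)-\lambda^4J(t))a\rangle\,dt\Big|=o(\lambda^4).$$
*Here, with $x_u=x-(t-u)y-up$,*
$$J(t)a(x,y)=(2\pi)^4\int\!\!\int_0^t|\hat W(y-p)|^4\big[(t-u)^2a(x_u,y)-2u(t-u)\,a(x_u,p)\big]\,du\,\nu_y(dp).$$

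The operator $J(t)$ is nonzero for $t>0$ and $W\neq0$, because its momentum kernel has an atom at $p=y$.

The main theorem of [GM2] is stated in Hilbert–Schmidt norm, but what is derived there is weak convergence. Theorem 1(b) shows that the norm statement cannot hold for all $a$ and $t$, since a strong limit of the groups $L_r$ would be a semigroup.

I do not prove that $\Xi$ is Poisson, so unconditional uniqueness of $L_*$ remains open. The hypothesis in (c) is a Berry–Tabor statement about lattice points alone. It involves no potential and no series, but I do not claim that it follows from the assumption of [GM2].

### 1.4 Standard tools

Write $W=\sigma v^2$ with $v=|W|^{1/2}$ and $\sigma(x)=\pm1$. In $L^2(\mathbb R^d)$ put
$$\phi_p=v\,e(p\cdot x),\qquad \Pi_p=|\phi_p\rangle\langle\phi_p|,\qquad \bar\Pi=\int\Pi_p\,\nu_y(dp).$$

**Scattering theory** (Agmon and Kato; see [A, RS]). The limit
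$$F=\lim_{s\downarrow0}\int\frac{\Pi_p\,dp}{E_p-E_y-is}$$
exists in norm, locally uniformly in $y\ne0$. It is compact, satisfies $\operatorname{Im}F=\pi\bar\Pi$, and tends to $0$ as $|y|\to\infty$. The operator $\lambda^{-1}\sigma+F$ is invertible, and
$$T(p,p')=\langle\phi_p,(\lambda^{-1}\sigma+F)^{-1}\phi_{p'}\rangle\qquad(p,p'\in S_y).$$

**Moore's theorem** [Z, §2.2]. A lattice in $SL_d(\mathbb R)$ acts ergodically on $SL_d(\mathbb R)/N$ whenever $N$ is a closed noncompact subgroup.

**Poisson calculus** [LP]. Let $\Xi$ be Poisson with intensity $\mu$. The Mecke formula is $\mathbb E\sum_{x\in\Xi}f(x,\Xi)=\int\mathbb Ef(x,\Xi+\delta_x)\,\mu(dx)$. For square-integrable functionals $f,g$,
$$\mathbb Ef\bar g=\sum_{n\ge0}\frac1{n!}\int\mathbb E\nabla^nf\;\overline{\mathbb E\nabla^ng}\,d\mu^n,\qquad \nabla^n_{x_1,\dots,x_n}f=\sum_{S\subset\{1,\dots,n\}}(-1)^{n-|S|}f\Big(\Xi+\sum_{j\in S}\delta_{x_j}\Big). \tag{3}$$

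## 2. Lattice points near a random sphere

All our statements are local in $|y|$. We therefore take $y$ uniform on a closed annulus $\mathcal A\not\ni0$ centred at the origin. This change of density preserves convergence in law and the conditional law of $\Xi$. Constants may depend on $\mathcal A$, and $r$ is small. Put $c_0=\frac14\min_{\mathcal A}E_y$.

The variable $\xi_m=(y\cdot m+|m|^2/2)/\varepsilon$ has density at most $C\varepsilon/|m|$. Hence
$$\mathbb E\sum_{0<|m|\le\delta}|f(\xi_m)|\le C\delta^{d-1}\|f\|_1\qquad(\delta>0). \tag{4}$$
Also, $|\xi_m|\le2c_0/\varepsilon$ forces $|m|\le C$.

**Lemma 3.** *Let $f$ be supported in $|\xi|\le c_0/\varepsilon$, with total variation $\operatorname{TV}(f)$. Put*
$$\mathcal D_f(x)=\sum_{m\in\Lambda}f(\xi_m)e(p_m\cdot x)-\frac1\varepsilon\int f\Big(\frac{E_p-E_y}\varepsilon\Big)e(p\cdot x)\,dp .$$
*There is $c>0$ such that, for every finite measure $\mu$ on $\mathbb R^d$,*
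$$\mathbb E\|\mathcal D_f\|_{L^2(\mu)}\le C_\mu\Big(\sqrt{\|f\|_1\operatorname{TV}(f)}+\operatorname{TV}(f)+\|f\|_1\,\mu(|x|\ge c/r)^{1/2}\Big).$$

*Proof.* Define $\mathcal D_f^{\alpha,E}$ by replacing $y+\Lambda$ with $\alpha+\Lambda$ and $E_y$ with $E$. Fix $E$ within $\varepsilon$ of the energies in $\mathcal A$, and take $\alpha$ uniform on $\mathbb R^d/\Lambda$. As in Kendall's method [K], Parseval's identity gives
$$\mathbb E_\alpha|\mathcal D_f^{\alpha,E}(x)|^2=\sum_{n\in\Lambda^*\setminus0}|k(x-n)|^2,\qquad k(x)=\frac1\varepsilon\int f\Big(\frac{E_p-E}\varepsilon\Big)e(p\cdot x)\,dp .$$
The Fourier transforms of spheres and balls decay like $|x|^{-(d-1)/2}$ and $|x|^{-(d+1)/2}$. Writing the radial function as a superposition of spheres, or of balls, gives
$$|k(x)|\le C\langle x\rangle^{-(d-1)/2}\min\Big(\|f\|_1,\frac{\operatorname{TV}(f)}{\varepsilon|x|}\Big).$$

Let $2c$ be the minimal distance in $\mathcal L$, and note that $\Lambda^*=r^{-1}\mathcal L$. By comparison with an integral, the terms with $|x-n|\ge c/r$ contribute at most
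$$C\int_0^\infty\min(\|f\|_1,\operatorname{TV}(f)/s)^2\,ds=2C\|f\|_1\operatorname{TV}(f).$$
There is at most one other term. It is $O(\|f\|_1^2)$ and occurs only if $|x|\ge c/r$.

In particular $N(\alpha,E)=\#\{p\in\alpha+\Lambda:E-\varepsilon\le E_p\le E\}$ has bounded second moment. Substituting $E=E_y+\varepsilon s$ and folding $y$ modulo $\Lambda$ gives
$$\mathbb E\int_0^1\|\mathcal D_f^{y,E_y+\varepsilon s}\|_{L^2(\mu)}\,ds\le C\int\mathbb E_\alpha\Big[N(\alpha,E)\,\|\mathcal D_f^{\alpha,E}\|_{L^2(\mu)}\Big]dE,$$
with $E$ in a bounded interval. By Cauchy–Schwarz, the stated bound holds for $\mathcal D_{f_1}$, where $f_1(\xi)=\int_0^1f(\xi-s)\,ds$.

Finally, $\|f-f_1\|_1$ and $|f(0)-f_1(0)|$ are at most $\operatorname{TV}(f)$. So (4) bounds the contribution of $f-f_1$ by $C_\mu\operatorname{TV}(f)$. ∎

Call a point process on $\mathbb R\times S_y$ **$d$-Poissonian** if it has two properties:

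* its law is invariant under all shears $(\xi,p)\mapsto(\xi+\eta\cdot(p-y),p)$, $\eta\in\mathbb R^d$;
* its $n$-th factorial moment measure is $(d\xi\,\nu_y(dp))^{\otimes n}$ for every $n\le d$.

The Poisson process of this intensity is an example.

**Proposition 4.** *The family $(y,\Xi_r)$ is tight. For any limit $(y,\Xi)$ and a.e. $y$, the conditional law of $\Xi$ is $d$-Poissonian.*

*Proof.* **Step 1: basic properties.** Tightness follows from (4). Write $(\xi_j,p_j)$ for the points of $\Xi$, and put $m_j=p_j-y$. Clearly $p_j\in S_y$. By (4), almost surely no $m_j$ vanishes and no $\xi_j$ takes a prescribed value.

Replacing $y$ by $y+\varepsilon\eta$ changes its law by $o(1)$ in total variation and adds $\eta\cdot m$ to $\xi_m$. This proves shear invariance.

Apply Lemma 3 with $f=(2M)^{-1}1_{[-M,M]}$ and $\mu=\delta_x$. Letting $r\to0$ gives, for $M\ge1$,
$$\mathbb E\Big|\frac1{2M}\sum_{|\xi_j|\le M}e(p_j\cdot x)-\int e(p\cdot x)\,\nu_y(dp)\Big|\le CM^{-1/2}. \tag{5}$$
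Taking $x$ rational and $M=2^n\to\infty$ shows that the $p_j$ are a.s. dense in $S_y$. Hence the $m_j$ span $\mathbb R^d$.

**Step 2: almost surely, any $d$ of the $m_j$ are linearly independent.** Points are counted with multiplicity. We show, for $k=1$ and then for $k=d-1$, that no further $m_j$ lies in the span of $k$ independent ones. This suffices, because the $m_j$ span $\mathbb R^d$.

Fix $M$ and a compact set $\mathcal C$ of independent $k$-tuples. For $\mathbf m=(m_1,\dots,m_k)\in\mathcal C\cap\Lambda^k$, let $V$ be its span, and let $h(m)$ be the component of $m$ orthogonal to $V$. Let $o\in V$ be the circumcentre, defined by $o\cdot m_i=|m_i|^2/2$, and put
$$\chi(m)=|m|^2/2-o\cdot m.$$

The event that $|\xi_{m_i}|\le M$ for all $i$ forces the $V$-component of $y$ to be $-o+O(\varepsilon)$. It therefore has probability $O(\varepsilon^k)$. If also $|\xi_m|\le M$, then $|m|\le C$ and $|\chi(m)|\le C(\varepsilon+|h(m)|)$. Integrating over the $V^\perp$-component of $y$ bounds the joint probability by $C\varepsilon^{k+1}/(\varepsilon+|h(m)|)$.

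Consequently, the probability that this happens for some $m\notin\{0,m_1,\dots,m_k\}$ with $|h(m)|<\delta$ is at most
$$C\varepsilon^k\sum_{\substack{s=\varepsilon,2\varepsilon,4\varepsilon,\dots\\ s\le2\delta}}\frac\varepsilon sN_{\mathbf m}(s). \tag{6}$$
Here $N_{\mathbf m}(s)$ counts the $m\in\Lambda\setminus\{0,m_1,\dots,m_k\}$ with $|m|\le C$, $|h(m)|\le s$ and $|\chi(m)|\le Cs$.

With strict inequalities, and $\mathbf m$ in the interior of $\mathcal C$, the existence of such points is an open condition on configurations. By the portmanteau theorem, it suffices to show that the total probability over the $O(\varepsilon^{-k})$ tuples tends to $0$ as $r\to0$ and then $\delta\to0$.

*The case $k=1$.* Every point counted by $N_{\mathbf m}(s)$ lies within $O(s)$ of the lattice point $0$ or $m_1$, and differs from it. Thus $N_{\mathbf m}(s)\le Cs^d/\varepsilon$, and the total is $O(\delta^{d-1})$. This settles $d=2$. It also shows that the $m_j$ are a.s. distinct.

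*The case $k=d-1$, $d\ge3$.* We may now require $m$ to be at distance greater than a fixed $\rho_0>0$ from $0,m_1,\dots,m_k$.

Let $n\in\Lambda^*$ be a primitive normal to $V$. The lattice $\Lambda$ consists of translates of $\Lambda\cap V$ at height spacing $1/|n|$. The lattice $\Lambda\cap V$ has covolume $\varepsilon|n|$ and bounded covering radius. So each layer has $O(1/(\varepsilon|n|))$ points in a ball of bounded radius.

For $\vartheta>0$, the number of tuples with $\varepsilon|n|<\vartheta$ is therefore at most
$$C\sum_{n\in\Lambda^*,\;0<|n|<\vartheta/\varepsilon}(\varepsilon|n|)^{1-d}\le C\vartheta\,\varepsilon^{-k}.$$
We discard them, at a cost $O(\vartheta)$ in probability. For each remaining tuple and $s\ge\varepsilon$, the slab $\{|m|\le C+2,\ |h(m)|\le2s\}$ contains at most $C_\vartheta s/\varepsilon$ lattice points.

Put $\ell=C'(\varepsilon/s)^{1/d}$. For suitable $C'$, Minkowski's theorem gives a nonzero $m_*\in\Lambda$ with $V$-component of length at most $\ell$ and $|h(m_*)|\le\ell s$. Any progression $m+\mathbb Zm_*$ through a counted point has at least $1/\ell$ points in the slab. So there are at most $C_\vartheta\ell s/\varepsilon$ such progressions.

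On each progression $\chi$ is quadratic, with leading coefficient $|m_*|^2/2\ge cr^2$. Hence $|\chi|\le Cs$ at only $O(1+\sqrt s/r)$ of its points. Since $\varepsilon^{1/d}=r$,
$$\frac\varepsilon sN_{\mathbf m}(s)\le C_\vartheta\big((\varepsilon/s)^{1/d}+s^{1/2-1/d}\big).$$
For any $K\geq1$, the scales $s>K\varepsilon$ in (6) thus contribute at most $C_\vartheta(K^{-1/d}+\delta^{1/2-1/d})$ in total.

It remains to show that the scales $s\le K\varepsilon$ contribute $o(1)$ for fixed $K$ and $\vartheta$. At these scales, for some constant $K'$,
$$|\det(\mathbf m,m)|\le K'\varepsilon,\qquad [\Lambda\cap V:\mathbb Zm_1+\dots+\mathbb Zm_k]\le K'.$$
Let $X$ be the space of all independent $k$-tuples. On $X\times\mathbb R^d$ define $\mu_r=\varepsilon^k\sum\delta_{(\mathbf m,m)}$, summing over all lattice tuples that satisfy these two conditions. This measure is invariant under the lattice $\Gamma=\{g\in SL_d(\mathbb R):g\mathcal L^*=\mathcal L^*\}$.

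On compact sets, the layer count shows that each $\mathbf m$ has boundedly many partners $m$. So the $\mu_r$ are locally bounded. Any vague limit $\mu$ is $\Gamma$-invariant, is absolutely continuous in $\mathbf m$, and is carried by the set where $m=\sum\alpha_im_i$ for some $\alpha\in\mathbb R^k$.

In the coordinates $(\mathbf m,\alpha)$, the group acts only on $\mathbf m$. We have $X=SL_d(\mathbb R)/N$ with $N\cong\mathbb R^{d-1}$, and Lebesgue measure on $X$ is invariant. Applying Moore's theorem to $\mu(\,\cdot\times\Omega)$ for bounded Borel $\Omega\subset\mathbb R^k$ gives $\mu=d\mathbf m\otimes\mu'(d\alpha)$.

The equation $\chi(m)=0$ reads $|\sum\alpha_im_i|^2=\sum\alpha_i|m_i|^2$. This is a nontrivial polynomial equation in $\mathbf m$, unless $\alpha$ is zero or a standard basis vector. Those two cases are excluded by $\rho_0$. Hence the compact sets
$$\mathcal K_\rho=\{\mathbf m\in\mathcal C,\ |m|\le C,\ |\chi(m)|\le\rho,\ \operatorname{dist}(m,\{0,m_1,\dots,m_k\})\ge\rho_0\}$$
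satisfy $\mu(\mathcal K_\rho)\to0$ as $\rho\to0$. The contribution in question is at most $C\mu_r(\mathcal K_{CK\varepsilon})$, so it tends to zero.

Letting $\delta\to0$, $K\to\infty$ and $\vartheta\to0$, in this order, completes Step 2.

**Step 3: the moment measures.** Let $n\le d$. Let $f\ge0$ be continuous, with compact support on which $m_1,\dots,m_n$ are independent and $y$ is interior to $\mathcal A$. The coarea formula and convergence of Riemann sums give
$$\int\sum_{\mathbf m\in\Lambda^n}f(y,(\xi_{m_i})_i,\mathbf m)\,dy\longrightarrow\int f(y,\xi,\mathbf m)\prod_i\delta(E_{y+m_i}-E_y)\,d\xi\,d\mathbf m\,dy .$$
By Fatou's lemma and Step 2, the $n$-th factorial moment measure of $\Xi$ has a density $\varrho\le1$ with respect to the Poisson one.

For independent $m_i$, the shears act transitively on $(\xi_1,\dots,\xi_n)$. So $\varrho$ does not depend on these variables. This use of invariance is familiar from stationary hyperplane processes [Ka].

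With $N_M=\#\{j:|\xi_j|\le M\}$, it follows that
$$(2M)^{-n}\,\mathbb E\big[N_M(N_M-1)\cdots(N_M-n+1)\big]=\mathbb E\int\varrho\,d\nu_y^{\otimes n}.$$
By (5) with $x=0$ and Fatou's lemma, the lower limit of the left side as $M\to\infty$ is at least $\mathbb E\,\nu_y(S_y)^n$. Thus $\varrho=1$ a.e. ∎

## 3. The limiting Hamiltonian

For $\beta\in[1,2]$ define the self-adjoint operator
$$B=\lambda^{-1}\sigma+F-(\log\beta+i\pi)\bar\Pi .$$
For each $y$, the analytic Fredholm theorem shows that $B$ is invertible for all but finitely many $\beta$. By Fubini's theorem we can fix $\beta$ so that $B$ is invertible for a.e. $y\in\mathcal A$. Any such choice works below, and $\beta=1$ is allowed for small $|\lambda|$. For $\beta=1$, the kernel $\langle\phi_p,B^{-1}\phi_{p'}\rangle$ is Heitler's reaction matrix.

Let $I_M=[-M,\beta M]$, with $M$ a power of two. Call a countable family $(\xi_j,p_j)$ in $\mathbb R\times S_y$ **admissible** if $\sum\langle\xi_j\rangle^{-2}<\infty$ and $\sum_{\xi_j\in I_M}\Pi_{p_j}/(\xi_j-i)$ converges in Hilbert–Schmidt norm as $M\to\infty$.

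For a continuous real function $\gamma$ on $S_y$ and nonreal $z$, put
$$D_j=\xi_j+\gamma(p_j),\qquad R=\operatorname{diag}\big((D_j-z)^{-1}\big),\qquad \Phi\delta_j=\phi_{p_j},\qquad Q(z)=\lim_M\sum_{\xi_j\in I_M}\frac{\Pi_{p_j}}{D_j-z}.$$
For an admissible family the limit exists, since changing $\gamma$ or $z$ adds an absolutely convergent series. The operators $\Phi R$ and $R\Phi^*$, defined by their matrices, are Hilbert–Schmidt.

**Lemma 5.** *An admissible family determines a self-adjoint operator $H$ on $\ell^2$, with compact resolvent, such that for every $\gamma$*
$$G(z):=(H+\gamma(p)-z)^{-1}=R-R\Phi^*(B+Q(z))^{-1}\Phi R. \tag{7}$$
*Let $A$ be a finite set of indices. Let $Q'(z)$ be the sum over $j\notin A$, and put $\Theta=(B+Q'(z))^{-1}$. Then*
$$G_{AA}=(D_A-z+\Phi_A^*\Theta\Phi_A)^{-1},\qquad G_{Aj}=-\frac{G_{AA}\Phi_A^*\Theta\phi_{p_j}}{D_j-z}\quad(j\notin A). \tag{8}$$

*Proof.* Suppose $(B+Q(z))u=0$. Taking the imaginary part of the inner product with $u$ gives $\langle\phi_{p_j},u\rangle=0$ for all $j$. Then $Bu=0$, so $u=0$. Since $Q(z)$ is compact, $B+Q(z)$ is invertible.

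Consider the finite Hermitian matrices $D+\Phi^*B^{-1}\Phi$ on $\{j:\xi_j\in I_M\}$. By the Woodbury identity, their resolvents, extended by zero, converge in norm to the right side of (7). This limit $G(z)$ is compact, obeys the resolvent identity, and satisfies $G(z)^*=G(\bar z)$.

It is also injective. If $G(z)u=0$, then $u_j=\langle\phi_{p_j},h\rangle$ with $h=(B+Q)^{-1}\Phi Ru$. It follows that $\Phi Ru=Qh$, so $Bh=0$ and $u=0$. Hence $G(z)$ is the resolvent of a self-adjoint operator.

The second resolvent identity passes to the limit and gives the dependence on $\gamma$. The Schur complement formulas (8) hold for the finite matrices, and they pass to the limit too. ∎

For a $d$-Poissonian process and a Hilbert-space-valued $f$, the sum $\sum f(\xi_j,p_j)$ has mean $\int f\,d\xi\,d\nu_y$ and variance $\int\|f\|^2d\xi\,d\nu_y$. So the increments of the series for $Q(i)$ have $L^2$ norm $O(M^{-1/2})$, and the process is a.s. admissible. It stays admissible when finitely many points are added.

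Moving the endpoints of $I_M$ by bounded amounts, even depending on $p$, a.s. does not change $Q$. Indeed, the expected change is $O(1/M)$, which is summable over powers of two.

Unless stated otherwise, $H$ is now built from $\Xi$ together with the **root** $(\xi_0,p_0)=(0,y)$.

## 4. Convergence for all times and couplings

Fix a subsequence along which $(y,\Xi_r)\to(y,\Xi)$ in law. On $\ell^2(\Lambda)$, let $H_r$ have matrix $\xi_m\delta_{mm'}+\lambda\hat W(m-m')$, and let $p$ be multiplication by $p_m$. Put
$$U_r^\pm=e\big(-t(H_r\pm\tfrac12\eta\cdot p)\big),\qquad U^\pm=e\big(-t(H\pm\tfrac12\eta\cdot p)\big).$$

**Bloch decomposition.** In the momentum variable $p=rk$, the kernel of $\operatorname{Op}_r(a)$ is a constant times $\tilde a((p-p')/\varepsilon,(p+p')/2)$. The operator $\mathcal H_r/\varepsilon$ acts on each coset of $\Lambda$ by the matrix $\varepsilon^{-1}E_p\delta_{pp'}+\lambda\hat W(p-p')$. On the two cosets $y\pm\varepsilon\eta/2+\Lambda$, this is $H_r\pm\frac12\eta\cdot p$ plus a common constant.

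Therefore, for $\tilde a\in C_c$, bounded $\eta$ and small $r$,
$$\widetilde{L_r(t)a}(\eta,y)=\sum_m(U_r^+)_{0m}\overline{(U_r^-)_{0m}}\;\tilde a(\eta,p_m). \tag{9}$$
The cross terms $m\ne m'$ vanish because $|m-m'|/\varepsilon\ge cr^{1-d}$.

**Nonresonant momenta.** With $\Phi_r\delta_m=\phi_{p_m}$, we have $H_r=\operatorname{diag}(\xi_m)+\lambda\Phi_r^*\sigma\Phi_r$. Parseval's identity and Cauchy–Schwarz give
$$\varepsilon\|\Phi_r\|^2\le\sup_x\sum_{n\in\Lambda^*}|W(x+n)|\le C. \tag{10}$$
We claim that, in operator norm,
$$\limsup_{r\to0}\mathbb E\Big\|\lambda^{-1}\sigma+\sum_{\xi_m\notin I_M}\frac{\Pi_{p_m}}{\xi_m-i}-B\Big\|\le CM^{-1/2}. \tag{11}$$

Split the range $|\xi|\le c_0/\varepsilon$ of the sum into $O(\log(1/r))$ dyadic pieces. The piece $f$ of $(\xi-i)^{-1}$ at $|\xi|\asymp2^n\ge M$ has $\|f\|_1\le C$ and $\operatorname{TV}(f)\le C2^{-n}$.

Apply Lemma 3 with $\mu$ the image of $|W(x)W(x')|\,dx\,dx'$ under $(x,x')\mapsto x-x'$. The $L^2(\mu)$ norm is then the Hilbert–Schmidt norm of the corresponding operator, and $\mu(|x|\ge c/r)=O(r^\kappa)$. So replacing the sum by its integral in this range costs $O(M^{-1/2})+o(1)$.

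In the range $|\xi|>c_0/\varepsilon$ the sum is a Riemann sum for $\Pi_p/(E_p-E_y-i\varepsilon)$. Here $\Pi_p$ is norm-continuous and the denominator is bounded below. By (10) and $\|\int\Pi_p\,dp\|=\|W\|_\infty$, momenta $|p|>K$ contribute $O(K^{-2})$ to both sum and integral. So the replacement costs $o(1)$.

The resulting integral converges, uniformly in $y$, to
$$F-\bar\Pi\int_{I_M}\frac{d\xi}{\xi-i}=B-\lambda^{-1}\sigma+O(1/M).$$
This proves (11).

**Resolvents.** By Skorokhod's theorem, we may assume that the pairs $(y,\Xi_r)$ converge almost surely. Label the points by increasing $|\xi|$, starting with the root, so that all operators act on $\ell^2(\mathbb N_0)$. The limiting $|\xi_j|$ are a.s. distinct by Proposition 4. So each labelled point converges, and $R_r=\operatorname{diag}((\xi_m-i)^{-1})$ converges in norm to $R$, taken with $\gamma=0$ and $z=i$.

By (11), $\lambda^{-1}\sigma+\Phi_rR_r\Phi_r^*\to B+Q(i)$ in norm, in probability. Next, $\|\Phi_rR_r1_{\xi\notin I_M}\|^2$ is the norm of the imaginary part of the sum in (11). Since $B$ is self-adjoint, (11) shows that this is small for large $M$. Hence $\Phi_rR_r\to\Phi R$ in norm, in probability, and likewise $R_r\Phi_r^*\to R\Phi^*$.

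The Woodbury identity for $H_r$ and (7) now give
$$\|(H_r-i)^{-1}-(H-i)^{-1}\|\to0\quad\text{in probability}.$$
To identify limits of expectations, we may pass to a further subsequence on which this holds almost surely.

For $f=(H-i)^{-1}u$, put $f_r=(H_r-i)^{-1}u$. Then $f_r\to f$ and $H_rf_r\to Hf$. We have $E_p=E_y+\varepsilon H_r-\varepsilon\lambda\Phi_r^*\sigma\Phi_r$, so $\||p|^2f_r\|$ is bounded by (10). The inequality $\|1_{j>N}|p|f_r\|^2\le\|1_{j>N}f_r\|\,\||p|^2f_r\|$ then gives $pf_r\to pf$.

Thus $(H_r\pm\frac12\eta\cdot p)f_r\to(H\pm\frac12\eta\cdot p)f$ for every $f$ in the domain of $H$. This implies strong resolvent convergence, and hence $U_r^\pm\to U^\pm$ strongly for all $t$ and $\eta$.

**The limit.** Write $\mathbb E_y$ for expectation given $y$, and define
$$P_t^\eta(y,\cdot)=\mathbb E_y\sum_jU^+_{0j}\overline{U^-_{0j}}\;\delta_{p_j}. \tag{12}$$
The right side of (9) is bounded by $\|\tilde a\|_\infty$. By dominated convergence, $\langle b,L_r(t)a\rangle$ converges to the value given by (2) whenever $\tilde a\in C_c$ and $\tilde b\in C_c(\mathbb R^d\times(\mathbb R^d\setminus0))$. Since $L_r(t)$ is unitary, it converges weakly to a contraction $L_*(t)$.

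The measure (12) has total variation at most one and is a probability measure for $\eta=0$. By Proposition 4 it is absolutely continuous with respect to $\delta_y+\nu_y$. Bounded a.e. approximation therefore extends (2) to all bounded Borel $\tilde a\in L^2$. By Duhamel's formula, $P^\eta_t(y,\cdot)$ is Lipschitz in $\eta$ in total variation, with constant $2\pi t|y|$.

## 5. The mean propagator and the proof of Theorem 1

The next lemma combines stationarity with analyticity, an idea used for random Herglotz functions by Aizenman and Warzel [AW].

**Lemma 6.** *Let $\Xi$ be $d$-Poissonian, and let $A\subset\mathbb R\times S_y$ be a deterministic finite set. Build $H$ from $A\cup\Xi$, and put $T_A=(T(p_j,p_l))_{j,l\in A}$. For $\operatorname{Im}z>0$ and $t\ge0$,*
$$\mathbb E\,G_{AA}(z)=(D_A+T_A-z)^{-1},\qquad \mathbb E\,e(-t(H+\gamma(p)))_{AA}=e(-t(D_A+T_A)).$$

*Proof.* On $S_y$ put $c(p)=y\cdot(y-p)=|p-y|^2/2$. Summing over the points of $\Xi$, define
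$$Q_s=\lim_M\sum_{\xi_j\in I_M}\frac{\Pi_{p_j}}{D_j-z-s\,c(p_j)},\qquad \operatorname{Im}s>-\frac{\operatorname{Im}z}{2|y|^2}.$$
This is holomorphic in $s$, and every scalar coefficient has positive imaginary part. As in Lemma 5, $B+Q_s$ is invertible, and its inverse has nonpositive imaginary part. Hence
$$\big(D_A-z+\Phi_A^*(B+Q_s)^{-1}\Phi_A\big)^{-1}$$
is holomorphic in $s$ and bounded by $1/\operatorname{Im}z$. By shear invariance its expectation is constant for real $s$, and therefore for all $s$. At $s=0$ the expectation is $\mathbb EG_{AA}(z)$, by (8).

For $s=i\tau$, the mean of $Q_s$ is $(\log\beta+i\pi)\bar\Pi$. Its variance is
$$\pi\|W\|_1^2\int\frac{\nu_y(dp)}{\operatorname{Im}z+\tau c(p)},$$
which tends to $0$ as $\tau\to\infty$. So $B+Q_{i\tau}\to\lambda^{-1}\sigma+F$ in probability. Bounded convergence gives the first identity. Uniqueness of Laplace transforms gives the second. ∎

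**Proof of (a).** Take $\eta=0$ and write $U=U^\pm$, so that $q_t(y)=\mathbb E_y|U_{00}|^2$. Lemma 6 gives $\mathbb E_yU_{00}=e(-tT(y,y))$. Hence $q_t(y)\ge\exp(-t\Sigma(y))$.

Since $H$ has compact resolvent, the spectral measure of $\delta_0$ is purely atomic, with masses $\pi_n$. By Wiener's theorem, the time average of $q_t(y)$ tends to $\mathbb E_y\sum\pi_n^2>0$.

If this limit were $1$, then $\delta_0$ would a.s. be an eigenvector. By (8) with $A=\{0\}$, the number $\langle\phi_y,(B+Q'(i\tau))^{-1}\phi_y\rangle$ would then be real for all $\tau>0$. But $Q'(i\tau)$ has mean $(\log\beta+i\pi)\bar\Pi$ and variance $O(1/\tau)$. So this number tends in probability to $T(y,y)$, which is not real when $\Sigma(y)>0$. ∎

**Proof of (b).** As $|y|\to\infty$, we have $T(y,p)-\lambda\hat W(y-p)\to0$ uniformly on $S_y$. So if $W\ne0$, then $\Sigma>0$ on a nonempty open set.

Suppose $L_*$ is a semigroup. By (2), $P^\eta_{t+s}=P^\eta_tP^\eta_s$ for a.e. $(\eta,y)$ and all rational $s,t\ge0$. By continuity in $\eta$, this holds at $\eta=0$ for a.e. $y$.

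The only possible atom of $P_s^0(p,\cdot)$ is at $p$, so $q_{t+s}(y)=q_t(y)q_s(y)$. Since $q_t(y)$ is continuous in $t$ and $q_0=1$, it is an exponential. Its time average then tends to $0$ or $1$, contradicting (a). ∎

**Proof of (c).** We evaluate (12) for the Poisson process. Consider $k$ deterministic points, now labelled $1,\dots,k$, with the root first. By Lemma 6, the mean propagator on them is $e(-t(D_A+T_A))$, where $D_j=\xi_j\pm\eta\cdot p_j/2$.

Expand its $(1,l)$ entry in the off-diagonal part of $T_A$. This gives an absolutely convergent sum over paths from $1$ to $l$. Inclusion–exclusion over the points other than $1$ and $l$ keeps exactly the paths that visit every point.

Let $u_j$ be the total time spent at $j$. Dividing it among $n_j$ visits contributes the volume $u_j^{n_j-1}/(n_j-1)!$. So the inclusion–exclusion sum equals
$$\int_{\sum u_j=t}g^{(k)}_l(u)\prod_{j=1}^ke\big(-u_j(\xi_j\pm\tfrac12\eta\cdot p_j+T(p_j,p_j))\big)\,du_2\cdots du_k . \tag{13}$$
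Since $\xi_1=0$, this is a Fourier transform in $\xi_2,\dots,\xi_k$. By Plancherel's theorem, the integral in these variables of the $+$ expression times the conjugate of the $-$ expression is
$$\int_{\sum u_j=t}|g_l^{(k)}(u)|^2\exp\Big(-\sum u_j\Sigma(p_j)\Big)\,e\Big(-\eta\cdot\sum u_jp_j\Big)\,du_2\cdots du_k .$$

Apply (3) to the root term of (12). Its kernels $\mathbb E\nabla^n$ are (13) with $k=n+1$ and $l=1$. This gives the terms $l=1$ of (1).

For the other terms of (12), apply the Mecke formula and then (3). The kernels are (13) with $k=n+2$ and $l=2$, and they carry the factor $1/(k-2)!$. By symmetry this gives the terms $l\ge2$ of (1).

All interchanges are justified by Cauchy–Schwarz and $\sum_j|U^\pm_{0j}|^2=1$. ∎

Taking $\eta=0$ in this calculation shows that the nonnegative weights in (1) have total mass one, for every $t$ and $\lambda$.

## 6. Proof of Theorem 2

Choose $\mathcal A$ to contain the momentum support of $b$. Take $|\lambda|$ small and $\beta=1$. Each upper limit in Theorem 2 is attained along a subsequence as in Theorem 1. So it suffices to compare (12) for a limit process with (12) for the Poisson process, uniformly over limit processes.

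Write $\mathbb E$ and $\mathbb E^P$ for the two expectations given $y$. Constants below are uniform in $y\in\mathcal A$, in $\eta$, $x_\pm$ and $\lambda$, and in the limit process.

**Step 1: reduction to resolvents.** Put $z_\pm=x_\pm+i$ with $x_\pm\in\mathbb R$, and
$$D_j^\pm=\xi_j\pm\tfrac12\eta\cdot p_j,\qquad G^\pm=(H\pm\tfrac12\eta\cdot p-z_\pm)^{-1},\qquad \omega_\pm=|D_0^\pm-z_\pm|^{-1},\qquad a_j=\tilde a(\eta,p_j).$$
We have $G^\pm=2\pi i\int_0^\infty e(tz_\pm)U^\pm dt$. With $\varphi_1(t)=\exp(4\pi t)\varphi(t)$, Plancherel's theorem gives
$$\int\varphi\sum_ja_jU^+_{0j}\overline{U^-_{0j}}\,dt=\frac1{4\pi^2}\iint\hat\varphi_1(x_+-x_-)\sum_ja_jG^+_{0j}\overline{G^-_{0j}}\,dx_+dx_- . \tag{14}$$

By Lemma 6, $G^\pm_{00}$ has the same mean $g_\pm=(D_0^\pm+T(y,y)-z_\pm)^{-1}$ for both processes. It therefore suffices to compare the means of
$$\mathcal X=\sum_ja_j\Psi_j^+\overline{\Psi_j^-},\qquad \Psi_j^\pm=G^\pm_{0j}-g_\pm\delta_{0j}.$$
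We have $\|\Psi^\pm\|\le2$. The identity $\sum_j|G^\pm_{0j}|^2=\operatorname{Im}G^\pm_{00}$ gives
$$\mathbb E\|\Psi^\pm\|^2=\mathbb E^P\|\Psi^\pm\|^2=\operatorname{Im}g_\pm-|g_\pm|^2\le C\omega_\pm^2. \tag{15}$$

**Step 2: moments.** Summing over non-root points, put
$$Q^\pm=\sum\frac{\Pi_{p_j}}{D_j^\pm-z_\pm},\qquad Y=\sum\frac{a_j\Pi_{p_j}}{(D_j^+-z_+)(D_j^--\bar z_-)},\qquad Z=1+\|Q^+\|_{HS}+\|Q^-\|_{HS}.$$
The first sum is understood as in Section 3. By Cauchy–Schwarz,
$$\|Y\|\le C\|\operatorname{Im}Q^+\|^{1/2}\|\operatorname{Im}Q^-\|^{1/2}\le CZ.$$

Split $Q^\pm$ into blocks $Q_{[n]}$ according to $2^n\le1+|D_j^\pm-x_\pm|<2^{n+1}$. If the $n$-th block has $N_{[n]}$ points, then for every integer $k\ge2$,
$$\|Q_{[n]}\|_{HS}^k\le C_k\|Q_{[n]}\|_{HS}^2\,(2^{-n}N_{[n]})^{k-2}.$$
For the Poisson process, $N_{[n]}$ has mean $O(2^n)$. Given $N_{[n]}$, the summands are independent, with norm $O(2^{-n})$ and, by symmetry, mean $O(4^{-n})$. So the right side has expectation $O_k(2^{-n})$. For $k=d$ it is a sum over $d$-tuples of points, so its expectation is the same for both processes.

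Thus the block series converges in $L^d$ at a uniform rate, and
$$\mathbb EZ^d\le C,\qquad \mathbb E^PZ^k\le C_k\quad\text{for all }k. \tag{16}$$
The series for $Y$ also converges in $L^d$, because $\sum_j|D^\pm_j-z_\pm|^{-2}$ has the finite Poisson $d$-th moment. By Proposition 4, every bounded real-multilinear form of degree at most $d$ in $Q^+,Q^-,Y$ has the same mean for both processes.

Define
$$\rho_\lambda=|\lambda|+(\mathbb E+\mathbb E^P)\big[Z^d\min(1,|\lambda|Z)\big]\le C .$$
We claim that for fixed $\eta$ and $x_\pm$,
$$\int_{\mathcal A}\rho_\lambda\,dy\to0\quad\text{as }\lambda\to0,\text{ uniformly over limit processes}. \tag{17}$$

The limit laws of $(y,\Xi_r)$ form a compact set. Along a convergent sequence in this set, $N_M=\#\{j\neq0:|\xi_j|\le M\}$ converges in law, and its $d$-th moment always equals that of the limit. So $N_M^d$ is uniformly integrable over the set. The block estimate gives $Z\le1+CN_M+Z'$, with $Z'$ uniformly small in $L^d$ for large $M$. Hence $Z^d$ is uniformly integrable, which proves (17).

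**Step 3: expansion on a good event.** Put $\Theta^\pm=(B+Q^\pm)^{-1}$, $\theta_\pm=\langle\phi_y,\Theta^\pm\phi_y\rangle$ and $T_0=T(y,y)$. By (8), $G^\pm_{00}=(D_0^\pm-z_\pm+\theta_\pm)^{-1}$ and
$$\mathcal X=G^+_{00}\overline{G^-_{00}}\Big[a_0\,g_+\overline{g_-}\,(T_0-\theta_+)\overline{(T_0-\theta_-)}+\langle\phi_y,\Theta^+Y(\Theta^-)^*\phi_y\rangle\Big].$$
Since $B=\lambda^{-1}\sigma+\operatorname{Re}F$, all factors have Neumann expansions in $\lambda$. The series for $\Theta^\pm$ and $T_0$ are majorised by $C\lambda/(1-C\lambda Z)$. Those for $G^\pm_{00}$ and $g_\pm$ are majorised by $\omega_\pm/(1-C\lambda Z)$.

So for a small constant $c>0$, on the event $\mathcal G=\{|\lambda|Z\le c\}$,
$$\mathcal X=\sum_{n\ge2}\lambda^nX_n,\qquad |X_n|\le C^nZ^{n-1}\omega_+\omega_- .$$
Here $X_n$ is a polynomial of degree at most $n-1$ in $Q^+,(Q^-)^*,Y$, with deterministic coefficients. Considering $\mathcal G$ and its complement separately gives
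$$\Big|\mathcal X1_{\mathcal G}-\sum_{n\le d+1}\lambda^nX_n\Big|\le C|\lambda|^{d+1}Z^d\min(1,|\lambda|Z)\,\omega_+\omega_- .$$
By Step 2, $\mathbb EX_n=\mathbb E^PX_n$ for $n\le d+1$. Hence
$$\big|(\mathbb E-\mathbb E^P)[\mathcal X1_{\mathcal G}]\big|\le C|\lambda|^{d+1}\rho_\lambda\,\omega_+\omega_- . \tag{18}$$
The same argument applies to $\|\Psi^\pm\|^2$ in place of $\mathcal X$, with the same event $\mathcal G$. In that case $Y$ is replaced by $\operatorname{Im}Q^\pm$, and $\omega_+\omega_-$ by $\omega_\pm^2$.

**Step 4: the bad event.** Fix $0<\delta\le1/4$. By (15), (16) and Markov's inequality, for $N$ large,
$$\mathbb E^P\big[\|\Psi^\pm\|^21_{\mathcal G^c}\big]\le C_N\min(|\lambda|^N,\omega_\pm^2)\le C_\delta|\lambda|^{d+2}\omega_\pm^{2-2\delta}.$$
The exact equality in (15) transfers this to the limit process. Subtracting the version of (18) for $\|\Psi^\pm\|^2$ from that equality gives
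$$\mathbb E\big[\|\Psi^\pm\|^21_{\mathcal G^c}\big]\le C_\delta|\lambda|^{d+1}\rho_\lambda\,\omega_\pm^{2-2\delta}.$$
By Cauchy–Schwarz and (18),
$$|\mathbb E\mathcal X-\mathbb E^P\mathcal X|\le C_\delta|\lambda|^{d+1}\rho_\lambda\,(\omega_+\omega_-)^{1-\delta}. \tag{19}$$

**Proof of (i).** Take $\delta=1/4$, insert (19) into (14), and integrate against $|\tilde b(\eta,y)|$. We have $\omega_\pm\le C\langle\eta\rangle\langle x_\pm\rangle^{-1}$. Also $\langle x\rangle^{-3/4}\in L^2(\mathbb R)$, $\hat\varphi_1\in L^1(\mathbb R)$, and $\tilde b$ decays rapidly in $\eta$. Dominated convergence and (17) give $o(|\lambda|^{d+1})$ along any sequence $\lambda\to0$ and any accompanying sequence of limit processes. ∎

**Proof of (ii).** Let $\varphi$ be a standard mollifier of width $h$ centred at $t$. Then $|\hat\varphi_1(x)|\le C\langle hx\rangle^{-2}$. Use (19) and Young's inequality, with $\hat\varphi_1\in L^{1/(4\delta)}$ and $\omega_\pm^{1-\delta}\in L^{1/(1-2\delta)}$. This bounds the smoothed difference by $C_\delta|\lambda|^{d+1}h^{-4\delta}$.

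By Lemma 6, for both processes and $s\ge0$,
$$\mathbb E\sum_j|U^\pm_{0j}(t+s)-U^\pm_{0j}(t)|^2=2-2\operatorname{Re}\mathbb EU^\pm_{00}(s)\le C\langle\eta\rangle s .$$
So removing the smoothing costs $O(h^{1/2})$. Taking $h=|\lambda|^{2d+2}$ gives the bound $O(|\lambda|^{(d+1)(1-8\delta)})$. Since $\delta$ can be arbitrarily small, (ii) follows. ∎

**Proof of (iii).** We have $w_{12}w_{21}=-4\pi^2\lambda^2|\hat W(p_1-p_2)|^2+O(|\lambda|^3)$. For bounded $t$ and $y\in\mathcal A$, the path sums give
$$g_1^{(2)}=u_1w_{12}w_{21}+O(\lambda^4),\qquad g_2^{(2)}=w_{12}(1+u_1u_2w_{12}w_{21})+O(|\lambda|^5),$$
$$g_1^{(3)}=O(|\lambda|^3),\qquad g_3^{(3)}=w_{12}w_{23}+O(|\lambda|^3).$$
Hence the terms $k\le3$ of $L_{GM}(t)a$ and $L_{LB}(t)a$ differ by $\lambda^4J(t)a+O(|\lambda|^5\|a\|_\infty)$.

The terms $k\ge4$ of $L_{LB}$ have mass $O(\lambda^6)$. Both series have nonnegative weights of total mass one, and $J(t)1=0$. So the terms $k\ge4$ of $L_{GM}$ have mass $O(|\lambda|^5)$. Therefore
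$$L_{GM}(t)a=L_{LB}(t)a+\lambda^4J(t)a+O(|\lambda|^5)$$
uniformly on $\mathbb R^d\times\mathcal A$. Since $d+1\ge4$, part (i) completes the proof. ∎
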